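\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
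\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}

\begin{document}

\title[Amplification and hybrid subconvexity on $GL(3)$]
{Amplification and hybrid subconvexity for twisted self-dual $L$-functions on $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a self-dual Hecke--Maass cusp form $\phi$ for $SL(3,\bbZ)$. For a primitive character $\chi$ whose conductor $q$ is $1$ or a prime, and $T=1+|t|$, we prove
\[
L(1/2+it,\phi\times\chi)\ll_{\phi,\ve}(qT)^{\ve}\big((qT)^{9/16}+q^{5/8}T^{1/2}\big).
\]
The previous exponent of $qT$ was $3/5$ in general and $4/7$ for $q=1$. For quadratic $\chi$, the square of the right side also bounds $L(1/2,\phi\times u_j\times\chi)$ for all but $O_\ve((qT)^\ve)$ Maass newforms $u_j$ of level dividing $q$ and spectral parameter of size $T$. We amplify the first moment of $GL(3)\times GL(2)$ $L$-functions, and estimate the off-diagonal terms by a large sieve inequality for Kloosterman sums whose moduli come from the amplifier.
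\end{abstract}

\keywords{$L$-functions, subconvexity, $GL(3)$, amplification, large sieve, Kloosterman sums}
\subjclass{11F66, 11F67, 11L05, 11M41}
\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

A hybrid subconvexity bound saves a power of the conductor when the modulus $q$ of a twisting character and an archimedean parameter grow together. For quadratic twists on $GL(1)$ and $GL(2)$, the cubic moment of Conrey--Iwaniec~\cite{CI} leads to hybrid bounds of Weyl strength, as Young~\cite{Young} showed. On $GL(3)$, the analogue of this moment was studied for self-dual forms by Li~\cite{Li} in the $t$-aspect and by Blomer~\cite{Blomer} in the $q$-aspect. Forms that are not self-dual can be treated by Munshi's delta method; see~\cite{Munshi,ALM}.

Let $\phi$ be a fixed self-dual Hecke--Maass cusp form for $SL(3,\bbZ)$ with Hecke eigenvalues $A(m,n)$. Let $q$ be $1$ or an odd prime, and let $\chi$ be a primitive character modulo $q$. When $\chi$ is real, we also take a Hecke--Maass newform $u_j$ of level dividing $q$ and trivial nebentypus, with spectral parameter $t_j$ and Hecke eigenvalues $\lambda_j(n)$. We study the entire functions given for $\Re(s)>1$ by
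\[
L(s,\phi\times\chi)=\sum_{n\ge1}\frac{A(1,n)\chi(n)}{n^s},\qquad
L(s,\phi\times u_j\times\chi)=\sum_{m,n\ge1}\frac{A(m,n)\lambda_j(n)\chi(m^2n)}{(m^2n)^s}.
\]
Write $T$ for $1+|t|$ or $1+|t_j|$, as appropriate. The first hybrid bounds are due to Huang~\cite{Huang}. For quadratic $\chi$ he proved
\begin{equation}\label{eq:Huang}
L(1/2,\phi\times u_j\times\chi)\ll(qT)^{3/2-\theta+\ve},\qquad
L(1/2+it,\phi\times\chi)\ll(qT)^{3/4-\theta/2+\ve},
\end{equation}
with $\theta=(35-\sqrt{1057})/56=0.044\ldots$. For $q=1$, Lin--Nunes--Qi~\cite{LNQ} obtained $\theta=3/10$, and Dasgupta--Leung--Young~\cite{DLY} obtained $\theta=5/14$. For prime $q$, the best bound we know of is due to Ganguly--Humphries--Lin--Nunes~\cite[Theorem 1.1, with $q_1=q$]{GHLN}:
\begin{equation}\label{eq:GHLN}
L(1/2,\phi\times u_j\times\chi),\quad |L(1/2+it,\phi\times\chi)|^2\ \ll_{\phi,\ve}\ (qT)^\ve\big((qT)^{6/5}+q^{5/4}T\big).
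\end{equation}
In the second estimate $\chi$ need not be real.

We lower the exponent $6/5$ to $9/8$.

\begin{theorem}\label{thm:main}
Let $q$ be $1$ or an odd prime, let $\chi$ be any primitive character modulo $q$, let $t\in\bbR$, and put $T=1+|t|$. Then, for every $\ve>0$,
\[
L(1/2+it,\phi\times\chi)\ll_{\phi,\ve}(qT)^{\ve}\big((qT)^{9/16}+q^{5/8}T^{1/2}\big).
\]
In particular, the second bound in \eqref{eq:Huang} holds with $\theta=3/8$ whenever $q\le T$.
\end{theorem}

The same argument applies in degree $6$, provided that $u_j$ does not have too many small Hecke eigenvalues.

\begin{theorem}\label{thm:cusp}
Let $q$ be $1$ or an odd prime, let $\chi$ be the real primitive character modulo $q$, and let $T\ge1$ and $\ve>0$. All but $O_\ve((qT)^\ve)$ of the newforms $u_j$ of level dividing $q$ with $T\le1+|t_j|\le2T$ satisfy
\[
L(1/2,\phi\times u_j\times\chi)\ll_{\phi,\ve}(qT)^{\ve}\big((qT)^{9/8}+q^{5/4}T\big).
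\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} saves a power over \eqref{eq:GHLN} whenever $q\le T^{4-\delta}$ for a fixed $\delta>0$. For $q=1$ it gives $L(1/2+it,\phi)\ll T^{9/16+\ve}$, in place of the bound $T^{4/7+\ve}$ of~\cite{DLY}.
\end{remark}

\begin{remark}
The natural goal is the Weyl bound $L(1/2+it,\phi\times\chi)\ll(qT)^{1/2+\ve}$, and we do not reach it. For $q\ge T^4$ we do not improve on \eqref{eq:GHLN}, which we simply quote in that range. We also cannot remove the exceptional set in Theorem~\ref{thm:cusp}. It consists of forms for which $\lambda_j(p)$ is small at most primes of a certain interval, and it is a well-known open problem to rule out such forms; see the discussion after~\cite[Theorem 4]{BK}. Inequality \eqref{eq:individual} below holds for every form.
\end{remark}

Here is the idea of the proof. Put $Q=qT$. As in \cite{Li,Blomer,Huang}, we average the nonnegative values $L(1/2,\phi\times\pi)$ over twists $\pi$ by $\chi$ of forms of level $q$, with spectral parameter within $U$ of $T$. Let $X=Q/U$. We insert an amplifier in the style of Duke--Friedlander--Iwaniec~\cite{DFI1}, supported on primes of size $P$. This reduces the diagonal term from $Q^2/X$ to $Q^2/(XP)$, and it twists the moment by $\lambda_\pi(c)$ with $c\asymp P^2$. Two applications of the Voronoi formula turn the off-diagonal term of the twisted moment into a sum of length $c^2X^4/Q^2$ involving Kloosterman sums modulo $c$. Its trivial bound is $X^{3/2}c$. We show that the average over $c$ has square-root cancellation when $X\ge Q^{1/2}$ and $P=QX^{-5/4}$. Both terms are then of size $QX^{1/4}$, and we take $X$ close to $\max(q,Q^{1/2})$.

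Several steps have precedents. Reciprocity formulae for the untwisted moment appear in~\cite{HK,GHLN}, and Kwan~\cite{Kwan} proved a twisted formula in level one. Merging the variable $m$ with the modulus of the Kloosterman sum, so that the Voronoi formula applies exactly, is a device found in~\cite{BK,HK,GHLN}. Cauchy's inequality was used by Luo~\cite{Luo} to exploit an average over auxiliary moduli. In the large sieve inequality, the sequence of Poisson summation, additive reciprocity and expansion in multiplicative characters is taken from~\cite{DLY}. We finish differently, with Plancherel's formula and a fourth moment estimate, so that only $L^2$ bounds are needed at $q$ and at infinity.

The standard tools are collected in \S\ref{sec:prelim}, and the twisted moment is set up in \S\ref{sec:setup}. We transform it in \S\ref{sec:voronoi} and \S\ref{sec:analytic}. The large sieve inequality is proved in \S\ref{sec:sieve}, and the degenerate terms are bounded in \S\ref{sec:error}. The theorems follow in \S\ref{sec:end}.

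Implied constants may depend on $\phi$ and $\ve$, and the value of $\ve$ may change from line to line. We write $e(x)=e^{2\pi ix}$. A quantity is negligible if it is $O_A(T^{-A})$ for every $A$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Automorphic forms and $L$-functions}

We have $A(m,n)=A(n,m)\in\bbR$. We put $A(m,-n)=A(m,n)$, and $A(m,n)=0$ if $n\notin\bbZ$. The form $\phi$ is a symmetric square lift. Its Satake parameters at $p$ are therefore $\beta_p,1,\beta_p^{-1}$, with $1\le|\beta_p|\le p^{7/32}$ by Kim--Sarnak~\cite{KS}. Let $\rho$ be the completely multiplicative function with $\rho(p)=|\beta_p|$. Then
\begin{equation}\label{eq:rho}
A(m,n)\ll|mn|^\ve\rho(|mn|),\qquad 1\le\rho(n)\le n^{7/32},\qquad\sum_{n\le x}\rho(n)^2\ll x^{1+\ve}.
\end{equation}
The first bound holds because $A(p^a,p^b)$ is a sum of at most $(a+b+1)^3$ powers $\beta_p^i$ with $|i|\le a+b$. For the last, note that $\rho(p)\le|A(p,1)|+2$, so that $\sum\rho(n)^2n^{-s}$ converges for $s>1$ by Rankin--Selberg theory.

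Let $\cF$ be the following family of automorphic representations of $PGL(2)$. Its cuspidal members are the twists $\pi=f\otimes\chi$, where $f$ is a Hecke--Maass newform of weight $0$, level dividing $q$ and nebentypus $\bar\chi^2$. Its other members are the Eisenstein representations $\pi_t$, $t\in\bbR$, with
\[
\lambda_{\pi_t}(p)=2\Re\big(\chi(p)p^{-it}\big).
\]
We write $t_\pi$ for the spectral parameter and $\lambda_\pi(n)\in\bbR$ for the Hecke eigenvalues. By \cite[Proposition 19.6]{DFI2},
\begin{equation}\label{eq:RS}
\sum_{p\le x}\lambda_\pi(p)^2\ll x\big(qx(1+|t_\pi|)\big)^\ve.
\end{equation}
The function
\[
L(s,\phi\times\pi)=\sum_{(mn,q)=1}\frac{A(m,n)\lambda_\pi(n)}{(m^2n)^s}
\]
is entire, of analytic conductor $\ll(q(1+|t_\pi|))^6$. We have $L(1/2,\phi\times\pi)\ge0$ for all $\pi\in\cF$. For cuspidal $\pi$ this is Lapid's theorem~\cite{Lapid}, and $L(1/2,\phi\times\pi_t)=|L(1/2+it,\phi\times\chi)|^2$.

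\subsection{The Kuznetsov formula}

Fix a small $\eta>0$. Let $T$ be large, let $T^\eta\le U\le T^{1-\eta}$, and put
\[
\Theta(t)=\operatorname{sech}\Big(\frac{t-T}U\Big)+\operatorname{sech}\Big(\frac{t+T}U\Big).
\]
This function is positive at every $t_\pi$. Let $S(c,n;d)$ be the usual Kloosterman sum. For $q\mid d$ put
\[
S^\chi(c,n;d)=\sideset{}{^*}\sum_{x\,(d)}\bar\chi(cx)\chi(n\bar x)\,e\Big(\frac{cx+n\bar x}d\Big).
\]

\begin{lemma}\label{lem:KTF}
There is a positive measure $\mu$ on $\cF$ such that, for $c,n\ge1$ with $(cn,q)=1$,
\[
\int_\cF\lambda_\pi(c)\lambda_\pi(n)\Theta(t_\pi)\,d\mu(\pi)=\delta_{c,n}\,q\cH_0+q\sum_{q\mid d}\frac{S^\chi(c,n;d)}d\,\cH\Big(\frac{4\pi\sqrt{cn}}d\Big).
\]
For $|t_\pi|\asymp T$, the mass of a cuspidal $\pi$, and the density of $\mu$ with respect to $dt$ on the Eisenstein part, are $\gg(qT)^{-\ve}$. We have $\cH_0\ll TU$ and $\cH(x)\ll T^2x^{3/4}$. Moreover, $\cH(x)$ is negligible unless $x\ge UT^{1-\ve}$, and
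\begin{equation}\label{eq:H}
\cH(x)=UT\int_{|v|\le T^\ve/U}\cos(x\cosh v)\,e\Big(\frac{vT}\pi\Big)g_0(Uv)\,dv+O(T^{-A}),
\end{equation}
where $g_0^{(j)}(y)\ll_{j,A}(1+|y|)^{-A}$.
\end{lemma}

\begin{proof}
The identity is the Kuznetsov formula of \cite[\S2.1]{GHLN} with nebentypus $\bar\chi^2$, multiplied by $\bar\chi(c)\chi(n)$. The masses there are $\asymp L(1,\Ad\pi)^{-1}$ and the density is $\asymp|L(1+2it,\chi^2)|^{-2}$. These $L$-values are $\ll(qT)^\ve$; see~\cite{XLi}. The assertions on $\cH$ are those of \cite[Lemma 7.1]{Young} and \cite[\S\S3--4]{Huang}. They follow from the Mehler--Sonine integral, which expresses $\cH(x)$ as a constant multiple of
\[
\int_\bbR\cos(x\cosh v)\int_\bbR\Theta(t)\,t\tanh(\pi t)\,e^{2itv}\,dt\,dv,
\]
and they require only $T^\eta\le U\le T^{1-\eta}$.
\end{proof}

\subsection{The Voronoi formula}

Let $\cJ$ be the Bessel kernel of $\phi$ on $\bbR^\times$, and write $G^\vee(x)=\int_\bbR G(y)\cJ(xy)\,dy$. With $x^{1/3}$ the real cube root, we have
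\begin{equation}\label{eq:J}
\cJ(x)=|x|^{-1/3}e(3x^{1/3})\,\cJ_0(x),\qquad x^j\cJ_0^{(j)}(x)\ll_j1\quad(x\ne0);
\end{equation}
see \cite[Lemmas 6 and 7]{Blomer} and~\cite{Qi}. For $g,k\ge1$ and $(a,k)=1$ put
\[
\cV(g,a,k;G)=\sum_{m\mid gk}\sum_{n\ne0}mA(m,n)\,S\Big(ga,n;\frac{gk}m\Big)G(m^2n).
\]
We use the Voronoi formula in both directions.

\begin{lemma}\label{lem:V}
For $G\in C_c^\infty(\bbR^\times)$ we have
\begin{align}
\sum_{n\ne0}A(g,n)e\Big(\frac{\bar an}k\Big)G(n)&=\frac1{gk^2}\sum_{n_1\mid gk}\sum_{n_2\ne0}n_1A(n_1,n_2)S\Big(ga,n_2;\frac{gk}{n_1}\Big)G^\vee\Big(\frac{n_1^2n_2}{gk^3}\Big),\label{eq:V1}\\
\cV(g,a,k;G)&=\frac1k\sum_{n\ne0}A(g,n)e\Big(\frac{\bar an}k\Big)G^\vee\Big(\frac{-n}{gk^3}\Big).\label{eq:V2}
\end{align}
\end{lemma}

\begin{proof}
Formula \eqref{eq:V1} is due to Miller--Schmid~\cite{MS}. It is equivalent to a functional equation between the entire Dirichlet series attached to its two sides; see \cite[\S4]{BK} or \cite[\S2.2]{GHLN}. On the even part ($\delta=0$) and the odd part ($\delta=1$), the factor in this equation is
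\[
\gamma_\delta(s)=i^{-\delta}\prod_{j=1}^3\frac{\Gamma_\bbR(s+\mu_j+\delta)}{\Gamma_\bbR(1-s-\mu_j+\delta)},
\]
where the $\mu_j$ are the archimedean parameters of $\phi$. The Mellin transform of $\cJ(\pm x)$ is $\frac12(\gamma_0\pm\gamma_1)$. Self-duality gives $\gamma_\delta(s)\gamma_\delta(1-s)=(-1)^\delta$. Solving the functional equation for the other series and applying Mellin inversion gives \eqref{eq:V2}.
\end{proof}

\subsection{Stationary phase and the large sieve}

We call a smooth function \emph{inert} if it is supported on a product of intervals $|y_i|\asymp Y_i$ and satisfies $\mathbf y^{\mathbf j}\partial^{\mathbf j}W(\mathbf y)\ll_{\mathbf j}T^{\ve(1+|\mathbf j|)}$. Mellin inversion separates the variables of an inert function at the cost of a factor $T^\ve$.

\begin{lemma}[{\cite[\S8]{BKY}, \cite{KPY}}]\label{lem:SP}
Let $W(u,\mathbf y)$ be inert and supported on $|u|\asymp1$. Let $\varphi$ be real with $\mathbf y^{\mathbf j}\partial_u^i\partial_{\mathbf y}^{\mathbf j}\varphi\ll Y$, where $Y\ge T^{3\ve}$. If $|\partial_u\varphi|\gg Y$ on the support of $W$, then $\int We(\varphi)\,du\ll Y^{-A}$. If $|\partial_u^2\varphi|\gg Y$ there and $\partial_u\varphi$ vanishes at $u_0(\mathbf y)$, then
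\[
\int We(\varphi)\,du=Y^{-1/2}e\big(\varphi(u_0(\mathbf y),\mathbf y)\big)W_1(\mathbf y)+O(Y^{-A})
\]
with $W_1$ inert.
\end{lemma}

\begin{lemma}[{\cite{Gallagher}, \cite[Chapter 9]{IK}}]\label{lem:LS}
For a positive integer $k$, real numbers $F,Z,M\ge1$, and complex numbers $a_n$,
\[
\sum_{\substack{f\le F\\(f,k)=1}}\ \sideset{}{^*}\sum_{\xi\,(f)}\ \sum_{\psi\,(k)}\int_{-Z}^Z\Big|\sum_{n\le M}a_n\xi\psi(n)n^{it}\Big|^2dt\ll(kFZM)^\ve(kF^2Z+M)\sum_{n\le M}|a_n|^2.
\]
Here $\xi$ runs over primitive characters and $\psi$ over all characters.
\end{lemma}

\section{Initial setup}\label{sec:setup}

From now until the end of \S\ref{subsec:prop} we assume that
\begin{equation}\label{eq:params}
q\le T^4,\qquad Q=qT,\qquad T^\eta\le U\le T^{1-\eta},\qquad X=Q/U\ge Q^{1/2},\qquad3\le P\le T.
\end{equation}
Let $\cP$ be the set of primes $p\ne q$ in $[P,2P]$. Let $\cC$ be the set of products of two distinct elements of $\cP$, and put $C=P^2$. Define
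\[
\cM(c)=\int_\cF L(1/2,\phi\times\pi)\lambda_\pi(c)\Theta(t_\pi)\,d\mu(\pi).
\]
Both theorems will be deduced from the following estimate.

\begin{proposition}\label{prop:moment}
Assume \eqref{eq:params}, and put
\[
\cE=\frac{Q^2}{XP}+X^{3/2}P+QX^{1/4}.
\]
Then $\cM(1)\ll_\eta T^\ve P\cE$, and for any complex numbers $x_c$ with $|x_c|\le1$,
\[
\sum_{c\in\cC}x_c\cM(c)\ll_\eta T^\ve P^2\cE.
\]
\end{proposition}

Let $c\in\cC\cup\{1\}$. The part of $\cM(c)$ with $|t_\pi|>2T$ is negligible, and for the other $\pi$ the conductor is $O(T^{30})$. Let $V$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. A contour shift to the left and the functional equation give
\[
L(1/2,\phi\times\pi)=\sum_{(mn,q)=1}\frac{A(m,n)\lambda_\pi(n)}{m\sqrt n}V\Big(\frac{m^2n}{T^{100}}\Big)+O(T^{-A}).
\]
We insert this and apply Lemma~\ref{lem:KTF}. By \eqref{eq:rho}, the diagonal term is $\ll T^\ve qTU\rho(c)c^{-1/2}$. Since $qTU=Q^2/X$ and $\sum_{c\in\cC}\rho(c)\ll T^\ve P^2$, this is acceptable in both parts of the proposition.

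In the off-diagonal term we apply a smooth dyadic partition to $m^2n$ and put $\ell=md$. As $S^\chi(c,n;d)=0$ when $(n,q)>1$, it remains to estimate, for $N_0\ll T^{100}$,
\begin{equation}\label{eq:R}
\cR(c)=q\sum_{q\mid\ell}\frac{\cT(\ell)}{\ell},\qquad
\cT(\ell)=\sum_{\substack{m\mid\ell\\(m,q)=1}}\sum_{n\ge1}mA(m,n)S^\chi\Big(c,n;\frac\ell m\Big)G(m^2n).
\end{equation}
Here
\[
G(y)=y^{-1/2}w(y/N_0)\,\cH\big(4\pi\sqrt{cy}/\ell\big),
\]
and $w$ is supported on $[1,2]$ with bounded derivatives. Since $c$ is squarefree, we can write
\[
g=(c,\ell),\qquad c=gc_1,\qquad\ell=gk,
\]
where $k$ runs over the multiples of $q$ that are coprime to $c_1$. We split $k$ into dyadic intervals. By Lemma~\ref{lem:KTF} and Weil's bound, we may discard all intervals except the $O(\log T)$ on which
\begin{equation}\label{eq:D}
D:=\frac{\sqrt{cN_0}}{gk}\gg UT^{1-\ve}.
\end{equation}

\section{Applying the Voronoi formula}\label{sec:voronoi}

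The sum $\cT(\ell)$ differs from $\cV(g,c_1,k;G)$ only at the prime $q$. Write $k=q^jk'$, where $j=2$ if $q>1$ and $q^2\mid k$, and $j=1$ otherwise.

\begin{lemma}\label{lem:T}
There are numbers $\varpi(x)$, for $x\not\equiv0\pmod q$, and $\kappa_{ij}$, depending only on $\phi$ and $\chi$, such that
\begin{equation}\label{eq:varpi}
\sum_x|\varpi(x)|^2\ll1,\qquad\sum_x\varpi(x)\ll1,\qquad\kappa_{ij}\ll q^{i/2},
\end{equation}
and
\[
\cT(gk)=\frac1k\sum_{n\ne0}B(n)\,e\Big(\frac{\bar c_1n}k\Big)G^\vee\Big(\frac{-n}{gk^3}\Big),
\]
where
\begin{equation}\label{eq:B}
B(n)=\delta_{j,1}A(g,n)\sum_{x\not\equiv0\,(q)}\varpi(x)e\Big(\frac{x\overline{c_1k'}n}q\Big)+\sum_{i=0}^3\kappa_{ij}A\Big(g,\frac n{q^i}\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $q=1$ this is \eqref{eq:V2}, with $B(n)=A(g,n)$. Let $q$ be prime.

Suppose that $j=2$. If $q^2\mid d$, the substitutions $x\mapsto x(1+ud/q)$ show that only the $x$ with $cx\equiv n\bar x\pmod q$ contribute to $S^\chi(c,n;d)$ and to $S(c,n;d)$. So these two sums are equal. It follows that
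\[
\cT(gk)=\cV(g,c_1,k;G)-\frac1q\sum_{u\,(q)}\cV\Big(g,c_1+\frac{uk}q,k;G\Big),
\]
because the terms with $q\mid m$ do not depend on $u$, while the other terms average to zero. By \eqref{eq:V2}, $B(n)$ equals $A(g,n)$ if $q\nmid n$ and $0$ otherwise. By the Euler product, this is
\[
A(g,n)-A(q,1)A(g,n/q)+A(q,1)A(g,n/q^2)-A(g,n/q^3).
\]

Suppose that $j=1$. For $q\nmid d$ we have
\[
S^\chi(c,n;qd)=S(c\bar q^2,n;d)\,f(cn\bar d^{\,2}),\qquad f(z)=\sum_{xy\equiv z\,(q)}\bar\chi(x)\chi(y)e\Big(\frac{x+y}q\Big).
\]
The function $f$ has mean $\kappa=\chi(-1)$, vanishes at $0$, and satisfies $\sum_z|f(z)|^2\le q^2$ by Parseval's identity. The functions $S(b,\cdot\,;q)$ with $b\not\equiv0$ have mean zero, and
\begin{equation}\label{eq:orth}
\sum_{z\,(q)}S(b,z;q)S(b',z;q)=q^2\delta_{b,b'}-q.
\end{equation}
They therefore form a basis of the functions of mean zero, and we can write
\[
f(z)=\kappa+\sum_{b\not\equiv0}\omega(b)S(b,z;q).
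\]
Taking $z=0$ gives $\sum_b\omega(b)=\kappa$. Then \eqref{eq:orth} gives $\sum_b|\omega(b)|^2\le2$.

Choose $a_b\equiv c_1\pmod{k'}$ with $a_b\equiv bc_1\pmod q$. The terms of $\cV(g,a_b,k;G)$ with $q\mid m$ do not depend on $b$. Their sum is
\begin{align*}
\cV'&=\sum_{m\mid gk'}\sum_{n\ge1}qmA(qm,n)S\Big(c,n;\frac{gk'}m\Big)G(q^2m^2n)\\
&=qA(q,1)\cV\big(g,c_1,k';G(q^2\cdot)\big)-q\cV\big(g,qc_1,k';G(q^3\cdot)\big),
\end{align*}
by the Hecke relation $A(qm,n)=A(q,1)A(m,n)-A(m,n/q)$ for $q\nmid m$. The expansion of $f$ now gives
\[
\cT(gk)=\sum_{b\not\equiv0}\omega(b)\cV(g,a_b,k;G)-\kappa\cV'+\kappa\cV(g,c_1\bar q^2,k';G).
\]
We apply \eqref{eq:V2} to each term, noting that $G(\lambda\,\cdot)^\vee(x)=\lambda^{-1}G^\vee(x/\lambda)$. The result is
\[
B(n)=A(g,n)\bigg(\sum_{b\not\equiv0}\omega(b)e\Big(\frac{(\bar b-1)\overline{c_1k'}n}q\Big)+\frac\kappa qe\Big(\frac{-\overline{c_1k'}n}q\Big)\bigg)-\kappa A(q,1)A\Big(g,\frac nq\Big)+\kappa qA\Big(g,\frac n{q^3}\Big).
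\]
This has the form \eqref{eq:B}, with $\kappa_{01}=\omega(1)$, $\varpi(-1)=\kappa/q$, and $\varpi(\bar b-1)=\omega(b)$ for $b\not\equiv0,1$. The bounds \eqref{eq:varpi} follow.
\end{proof}

By additive reciprocity, $e(\bar c_1n/k)=e(-\bar kn/c_1)e(n/(c_1k))$. Hence
\begin{equation}\label{eq:R2}
\cR(c)=q\sum_{gc_1=c}\ \sum_{\substack{q\mid k\\(k,c_1)=1}}\sum_{n\ne0}B(n)e\Big(\frac{-\bar kn}{c_1}\Big)\Phi_0(n),\qquad
\Phi_0(y)=\frac1{gk^2}e\Big(\frac y{c_1k}\Big)G^\vee\Big(\frac{-y}{gk^3}\Big).
\end{equation}
We will apply \eqref{eq:V1} to the $n$-sum, so we need the transform of $\Phi_0$.

\section{Analytic separation of variables}\label{sec:analytic}

We say that a smooth function $I$ on $\bbR$ has \emph{frequency $Z$} if it is supported on $|u|\ll1$ and $I^{(j)}\ll_jZ^j$ for all $j\ge0$.

\begin{lemma}\label{lem:Phi}
Fix $N_0$ and $g$, and let $k$ and $c$ vary in dyadic ranges on which \eqref{eq:D} holds. There is $\Phi\in C_c^\infty(\bbR^\times)$ with $\Phi_0(n)=\Phi(n)+O((T|n|)^{-A})$ and with the following property. For $|x|\ge T^{-100}$, up to an error $O(T^{-A}(1+|x|)^{-A})$, the transform $\Phi^\vee(x)$ is a sum of $O(\log T)$ terms
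\begin{equation}\label{eq:Phi}
\frac{U\sqrt Z}{\sqrt{gk|x|}}\,I\Big(\frac{c_1kxT^2}{Z^4}\Big)W(x,k,c).
\end{equation}
Here $1\le Z\ll T^{1+\ve}/U$, the function $I$ has frequency $Z$, and $W$ is inert. The data $Z$, $I$, $W$ depend on the dyadic ranges but not on the individual $k$ and $c$.
\end{lemma}

\begin{proof}
We evaluate three integrals in turn by Lemma~\ref{lem:SP}, treating the two signs of $y$ separately. The letter $W$ denotes inert functions, which also depend inertly on $D$. Put $\zeta=y/(c_1k)$.

First insert \eqref{eq:H} and \eqref{eq:J} into $G^\vee(-y/(gk^3))$, and write the variable of integration as $N_0u$. Since $yN_0/(gk^3)=\zeta D^2$, the phase of the $u$-integral is
\[
\pm2D\sqrt u\cosh v-3(\zeta D^2u)^{1/3}.
\]
The integral is negligible, with rapid decay in $y$, unless $\pm\zeta\asymp D$. In that case there is one nondegenerate critical point, with critical value $-\zeta/\cosh^2v$. The amplitude is $N_0^{1/2}D^{-3/2}$, and $N_0^{1/2}=gkD/\sqrt c$. Taking into account the factor $e(\zeta)$ in $\Phi_0$, we may replace $\Phi_0(y)$ by
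\[
\frac{UT}{k\sqrt{cD}}\int_{|v|\le T^\ve/U}e\Big(\zeta\tanh^2v+\frac{vT}\pi\Big)g_0(Uv)\,W\Big(\frac\zeta D,\cosh v\Big)dv.
\]

Next put $Z_0=T^2/D$, so that $Z_0\ll T^{1+\ve}/U$. Suppose that $Z_0\ge T^{10\ve}$. Integration by parts restricts $v$ to $|v|\asymp T/D$. There the phase has size $Z_0$ and one nondegenerate critical point, with critical value
\[
\varphi(\zeta)=-\frac{T^2}{4\pi^2\zeta}\Big(1+O\Big(\frac{T^2}{\zeta^2}\Big)\Big).
\]
The bracket is an analytic function of $T/\zeta\ll T^\ve/U$. So we may take
\begin{equation}\label{eq:Phi2}
\Phi(y)=\frac{UT}{kD\sqrt c}\,e(\varphi(\zeta))\,W\Big(\frac\zeta D\Big).
\end{equation}
If $Z_0<T^{10\ve}$, we substitute $v=uD^{-1/2}$ and restrict to $|u|\le T^{10\ve}$ by integration by parts. This gives \eqref{eq:Phi2} with $\varphi=0$, after enlarging $\ve$.

Finally put $z=c_1kx$. By \eqref{eq:J} and \eqref{eq:Phi2},
\[
\Phi^\vee(x)=\frac{U\sqrt{Z_0}}{\sqrt{gk|x|}}\,(|z|D)^{1/6}\int e\big(\varphi(Du)+3(zDu)^{1/3}\big)W(u)\,\cJ_0(zDu)\,du.
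\]
In the first case, the integral is negligible unless $|z|D\asymp Z_0^3$, that is, $|z|\asymp Z_0^4/T^2$. It then equals $Z_0^{-1/2}e(\vartheta(z))$ times an inert function, where $\vartheta(z)$ is the critical value of $\zeta\mapsto\varphi(\zeta)+3(z\zeta)^{1/3}$. The function $\vartheta$ does not depend on $D$, and $z^j\vartheta^{(j)}(z)\ll Z_0$. We fix $Z\asymp Z_0$ and take $I(u)$ to be $e(\vartheta(uZ^4/T^2))$ times a cutoff to $|u|\asymp1$.

In the second case, the integral is negligible unless $|z|D\le T^{O(\ve)}$, which implies $|z|T^2\le T^{O(\ve)}$. It is then inert on dyadic ranges of $x$. We take $Z=T^{O(\ve)}$ large enough, and for $I$ a fixed cutoff equal to $1$ on $[-1,1]$.
\end{proof}

We call a function $K$ on $\bbZ/q\bbZ$ \emph{normalized} if $K(0)\ll1$ and $\sum_z|K(z)|^2\ll q$. The constant function $1$ is normalized. By \eqref{eq:varpi} and \eqref{eq:orth}, so is
\[
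K_\chi(z)=q^{-1/2}\sum_{x\not\equiv0\,(q)}\varpi(x)S(\bar x,z;q).
\]

\begin{lemma}\label{lem:Sigma}
Up to a negligible error, $\cR(c)$ is a sum, over $g\mid c$ and $n_1\mid c$, of $O(T^\ve)$ expressions
\begin{multline}\label{eq:Sigma}
\Sigma_{g,n_1}(c)=\frac{U\sqrt{qZ}}{g\sqrt{c_1}}\sum_{(k',c_1)=1}\sum_{n_2\ne0}\frac{\alpha(k',n_1,n_2)}{\sqrt{k'|n_2|}}\,S\Big(-g\bar q^2q^rk',n_2;\frac c{n_1}\Big)\\
\times K\big(gk'n_1^2n_2\bar c^{\,2}\big)\,I\Big(\frac{q^rk'n_1^2n_2T^2}{gq^2c_1^2Z^4}\Big)W(k',n_2,c).
\end{multline}
Here $\alpha(k',n_1,n_2)\ll T^\ve\rho(n_1|n_2|)$, $0\le r\le4$, $q\le qZ\ll XT^\ve$, $I$ has frequency $Z$, and $W$ is inert. Either $K=1$, or $K=K_\chi$ and $r=0$. For $g=n_1=1$, the data $\alpha,r,Z,I,W,K$ are the same for all $c\in\cC$.
\end{lemma}

\begin{proof}
In \eqref{eq:R2} we replace $\Phi_0$ by $\Phi$ and insert \eqref{eq:B}.

For the term with $\kappa_{ij}$, replace $n$ by $q^in$ and apply \eqref{eq:V1} with modulus $c_1$ to $\Phi(q^i\cdot)$. By \eqref{eq:Phi}, this gives \eqref{eq:Sigma} with
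\[
r=2+j-i,\qquad K=1,\qquad\alpha=\kappa_{ij}q^{(1-i-j)/2}A(n_1,n_2).
\]

In the term with $\varpi(x)$, the additive character is $e(\bar an/(qc_1))$, where $a\equiv\bar xk'\pmod q$ and $a\equiv-k'\pmod{c_1}$. We apply \eqref{eq:V1} with modulus $qc_1$, which produces a sum over the divisors of $qc$. For a divisor $n_1$ of $c$ we have
\[
S\Big(ga,n_2;\frac{qc}{n_1}\Big)=S\Big(-g\bar q^2k',n_2;\frac c{n_1}\Big)S\big(\bar x,gk'n_1^2n_2\bar c^{\,2};q\big).
\]
Summing over $x$ gives \eqref{eq:Sigma} with $r=0$, $K=K_\chi$ and $\alpha=A(n_1,n_2)$. For the divisor $qn_1$, the Kloosterman sum is $S(-gk',n_2;c/n_1)$. This gives $r=2$, $K=1$ and $\alpha=q^{-1/2}A(qn_1,n_2)\sum_x\varpi(x)$.

In every case we absorb into $\alpha$ the dyadic restriction on $k'$ and, if $j=1$, the condition $(k',q)=1$. The bound for $\alpha$ follows from \eqref{eq:rho} and \eqref{eq:varpi}.
\end{proof}

\section{A large sieve inequality for Kloosterman sums}\label{sec:sieve}

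This section uses nothing about $\phi$. We write $\|x\|^2=\sum_c|x_c|^2$.

\begin{proposition}\label{prop:sieve}
Let $N\gg1$ and $Z\ge1$. Let $K$ be normalized, and let $I$ have frequency $Z$. Put $R=2+qZNC$. For any complex numbers $x_c$,
\[
\sum_{n\in\bbZ}\bigg|\sum_{c\in\cC}x_c\frac{S(\bar q^2n,1;c)}{\sqrt c}K(n\bar c^{\,2})\,I\Big(\frac{nC^2}{Nc^2}\Big)\bigg|^2\ll R^\ve\big(N+C(qZ)^{3/2}\big)\Big(1+\frac C{\sqrt N}\Big)\|x\|^2.
\]
\end{proposition}

\begin{proof}
We open the square and call the two moduli $c$ and $c'$. By Weil's bound, the terms $c=c'$ contribute $O((N+q)\|x\|^2)$.

Let $c\ne c'$ and $p=(c,c')$, so that $p$ is $1$ or a prime in $\cP$. By Poisson summation modulo $M=qcc'/p$, the coefficient of $x_c\bar x_{c'}$ is
\begin{equation}\label{eq:Poisson}
\frac{Np}{qC^2\sqrt{cc'}}\sum_{h\in\bbZ}\mathfrak S(h)\,\cI\Big(\frac{c'}c,\frac{hNp}{qC^2}\Big),
\end{equation}
where
\begin{align*}
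\mathfrak S(h)&=\sum_{n\,(M)}S(\bar q^2n,1;c)S(\bar q^2n,1;c')K(n\bar c^{\,2})\overline{K(n\bar c'^{\,2})}\,e\Big(\frac{hn}M\Big),\\
\cI(y,\lambda)&=\int_\bbR I(uy)\overline{I(u/y)}\,e(-\lambda u)\,du.
\end{align*}
For $y\asymp1$ we have $\cI(y,\lambda)\ll(1+|\lambda|/Z)^{-A}$. So we may assume that $|h|\le H/p$, where
\[
H=R^\ve qZC^2/N.
\]
The sum $\mathfrak S(h)$ factors by the Chinese remainder theorem. For $(a,d)=1$ we have
\begin{equation}\label{eq:FT}
\sum_{n\,(d)}S(an,1;d)e\Big(\frac{bn}d\Big)=\begin{cases}d\,e(-a\bar b/d),&(b,d)=1,\\0,&\text{otherwise.}\end{cases}
\end{equation}
Taking $d=c/p>1$ shows that $\mathfrak S(0)=0$.

\smallskip
\emph{Step 1: the terms with $p>1$.}
The factors of $\mathfrak S(h)$ modulo $c/p$ and $c'/p$ are $O(P)$ by \eqref{eq:FT}. The factor modulo $q$ is $O(q)$ by Cauchy's inequality. For certain units $a_1,a_2$, the factor modulo $p$ is
\[
p\sideset{}{^*}\sum_{\substack{u,v\,(p)\\a_1u+a_2v+h\equiv0}}e\Big(\frac{\bar u+\bar v}p\Big)\ll p^{3/2}(h,p)^{1/2},
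\]
by Weil's bound. Hence \eqref{eq:Poisson} is $\ll NHP^{-5/2}$. Each $c$ shares a prime with $O(P)$ values of $c'$, so these terms contribute $\ll R^\ve qZC^{5/4}\|x\|^2$. This is acceptable, because
\[
qZC^{4/3}=N^{1/3}\big(C^2(qZ)^{3/2}N^{-1/2}\big)^{2/3}.
\]

\smallskip
\emph{Step 2: reciprocity.}
Let $p=1$. By \eqref{eq:FT}, $\mathfrak S(h)$ vanishes unless $(h,cc')=1$, and then
\[
\mathfrak S(h)=cc'\,e\Big(-\frac{\overline{qh}\,c'}c-\frac{\overline{qh}\,c}{c'}\Big)\cK(c'\bar c,h),\qquad\cK(y,h)=\sum_{n\,(q)}K(ny)\overline{K(n\bar y)}\,e\Big(\frac{hn}q\Big).
\]
By additive reciprocity, the exponential factor equals
\[
e\Big(\frac{c'\bar c+c\bar c'}{qh}\Big)e\Big(-\frac{c'/c+c/c'}{qh}\Big).
\]
Let $w_0$ be smooth, supported on $[1/8,8]$, and equal to $1$ on $[1/4,4]$. Define functions on $(\bbZ/qh\bbZ)^\times$ and on $(0,\infty)$ by
\[
G_h(y)=\cK(y,h)e\Big(\frac{y+\bar y}{qh}\Big),\qquad\cI_h(y)=w_0(y)\,\cI\Big(y,\frac{hN}{qC^2}\Big)e\Big(-\frac{y+1/y}{qh}\Big).
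\]
With $z_c=\sqrt c\,x_c$, the terms with $p=1$ contribute $N(qC^2)^{-1}\cO$, where
\[
\cO=\sum_{0<|h|\le H}\ \sum_{\substack{(c,c')=1\\(cc',h)=1}}z_c\bar z_{c'}\,G_h(c'\bar c)\,\cI_h(c'/c).
\]
The point is that the kernel depends on $c$ and $c'$ only through their ratio.

\smallskip
\emph{Step 3: the $L^2$ norm of the kernel.}
Put
\[
m_q(h)=\frac1{\varphi(q)}\sideset{}{^*}\sum_{y\,(q)}|\cK(y,h)|^2,\qquad m_\infty(h)=\int_0^\infty|\cI_h(y)|^2\frac{dy}y.
\]
The map $(n,y)\mapsto(ny,n\bar y)$ is at most two-to-one on pairs of units. So Parseval's identity gives
\[
\sum_{h\,(q)}m_q(h)=\frac q{\varphi(q)}\sideset{}{^*}\sum_{y\,(q)}\sum_{n\,(q)}|K(ny)K(n\bar y)|^2\ll q^2.
\]
When $h$ runs through a class modulo $q$, the points $hN/(qC^2)$ are spaced by $N/C^2$. By Plancherel's formula, $\cI(y,\cdot)$ and its derivative have bounded $L^2$ norm. The Sobolev--Gallagher inequality therefore shows that the sum of $m_\infty(h)$ over the class is $O(1+C^2/N)$. Thus
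\begin{equation}\label{eq:mass}
\sum_{h\ne0}m_q(h)m_\infty(h)\ll q^2(1+C^2/N).
\end{equation}

\smallskip
\emph{Step 4: expansion in characters.}
Write $h=\pm q^jh'$ with $(h',q)=1$, taking $j=0$ if $q=1$. At the cost of a factor $R^\ve$, we fix the sign and $j$. We expand
\[
G_h(y)=\sum_{\psi\,(q^{j+1})}\sum_{\xi\,(h')}\widehat G_h(\psi\xi)\,\psi\xi(y),\qquad\cI_h(y)=\int_\bbR\widehat\cI_h(t)\,y^{it}\,dt.
\]
Since $\cI_h^{(i)}\ll Z^i$, we may restrict to $|t|\le ZR^\ve$. We claim that for each $f\mid h'$,
\begin{equation}\label{eq:cond}
\sum_\psi\sum_{\cond\xi=f}|\widehat G_h(\psi\xi)|^2\ll R^\ve\,\frac f{h'}\,m_q(h).
\end{equation}
Indeed, $G_h$ is the product of a function modulo $q^{j+1}$ of mean square $m_q(h)$, and of functions $e(a(y+\bar y)/l^s)$ with $l\nmid a$, one for each prime power $l^s\,\|\,h'$. So the left side of \eqref{eq:cond} factors. If $l^s\mid f$, the factor at $l$ is at most $1$ by Parseval's identity. Suppose instead that $l^i\,\|\,f$ with $0\le i<s$. A Kloosterman sum modulo $l^s$ with unit arguments, twisted by an imprimitive character, has absolute value at most $4l^{s/2}$; see \cite[\S2.6]{DLY}. There are at most $l^i$ characters of conductor $l^i$, so the factor at $l$ is at most $64l^{i-s}$. This proves \eqref{eq:cond}.

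Cauchy's inequality, together with \eqref{eq:mass} and \eqref{eq:cond}, now gives
\begin{equation}\label{eq:O}
|\cO|^2\ll R^\ve q^2\Big(1+\frac{C^2}N\Big)\cS,\qquad
\cS=\sum_{\substack{h'\le H/q^j\\(h',q)=1}}\sum_\psi\sum_{\xi\,(h')}\frac{\cond\xi}{h'}\int_{|t|\le ZR^\ve}|b_{h'}(\psi\xi,t)|^2dt,
\end{equation}
where
\[
b_{h'}(\psi\xi,t)=\sum_{\substack{(c,c')=1\\(cc',h')=1}}z_c\bar z_{c'}\,\psi\xi(c'\bar c)\,(c'/c)^{it}.
\]

\smallskip
\emph{Step 5: the fourth moment.}
Let $\xi^*$ be the primitive character inducing $\xi$, and put
\[
F_d=\sum_{c\in\cC,\ d\mid c}\bar z_c\,\psi\xi^*(c)\,c^{it}.
\]
By M\"obius inversion,
\[
|b_{h'}(\psi\xi,t)|=\bigg|\sum_{(d,h')=1}\mu(d)\Big|\sum_{d'\mid h'}\mu(d')F_{dd'}\Big|^2\bigg|\ll R^\ve\sum_d|F_d|^2.
\]
The right side does not depend on $h'$, and the sum of $f/h'$ over the multiples $h'\le H$ of $f$ is $O(R^\ve)$. So Minkowski's inequality gives
\[
\cS^{1/2}\ll R^\ve\sum_d\bigg(\sum_{\substack{f\le H/q^j\\(f,q)=1}}\ \sideset{}{^*}\sum_{\xi^*\,(f)}\ \sum_{\psi\,(q^{j+1})}\int_{|t|\le ZR^\ve}|F_d|^4\,dt\bigg)^{1/2}.
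\]
The Dirichlet polynomial $F_d^2$ has length at most $16C^2$, and the $\ell^2$ norm of its coefficients is $\ll\sum_{d\mid c}|z_c|^2$. Each $c$ has four divisors. Hence Lemma~\ref{lem:LS} gives
\[
\cS^{1/2}\ll R^\ve(qZH^2+C^2)^{1/2}\,C\|x\|^2.
\]
Inserting this into \eqref{eq:O}, we obtain
\[
\frac N{qC^2}|\cO|\ll R^\ve\Big(1+\frac C{\sqrt N}\Big)\Big(N+\frac{NH\sqrt{qZ}}C\Big)\|x\|^2.
\]
Since $NH=R^\ve qZC^2$, the proposition follows.
\end{proof}

\section{Contribution from the error terms}\label{sec:error}

We now estimate \eqref{eq:Sigma} by absolute values. If $K$ is normalized, $(u,q)=1$ and $M\le T^{O(1)}$, then Cauchy's inequality and \eqref{eq:rho} give
\begin{equation}\label{eq:trivial}
\sum_{k'|n|\le M}\frac{\rho(|n|)}{\sqrt{k'|n|}}|K(uk'n)|\ll T^\ve(M+q)^{1/2}.
\end{equation}
We will also use the inequalities
\begin{equation}\label{eq:sizes}
U\sqrt{qZ}\cdot\frac{qZ^2}T\ll T^\ve X^{3/2},\qquad U\sqrt{qZ}\cdot\sqrt q\ll T^\ve Q,
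\end{equation}
which follow from $Z\ll T^{1+\ve}/U$.

\begin{lemma}\label{lem:error}
We have $\Sigma_{g,n_1}(c)\ll T^\ve\rho(c)\big(X^{3/2}c_1/n_1+Q\big)$.
\end{lemma}

\begin{proof}
The support of $I$ restricts the sum to $k'|n_2|\ll M=gq^2c_1^2Z^4/(Tn_1)^2$. Since $(k',c_1)=1$, Weil's bound shows that the Kloosterman sum in \eqref{eq:Sigma} is $\ll(c/n_1)^{1/2}(g,n_2)^{1/2}$. We write $d=(g,n_2)$ and $n_2=dn$, and apply \eqref{eq:trivial}. This gives
\[
\Sigma_{g,n_1}(c)\ll T^\ve U\sqrt{qZ}\,\frac{\rho(n_1)}{\sqrt{gn_1}}\sum_{d\mid g}\rho(d)\,(M+q)^{1/2}.
\]
Now use $\rho(n_1)\le\sqrt{n_1}$ and \eqref{eq:sizes}.
\end{proof}

For $c=1$ the lemma gives $\cR(1)\ll T^\ve(X^{3/2}+Q)$. This proves the bound for $\cM(1)$ in Proposition~\ref{prop:moment}. If $c\in\cC$ and $gn_1>1$, then $c_1/n_1\ll P$. These terms therefore contribute $O(T^\ve P^2(X^{3/2}P+Q))$ to $\sum_cx_c\cR(c)$, which is acceptable.

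In $\Sigma_{1,1}(c)$ we have $(k',c)=1$, so the Kloosterman sum equals $S(-\bar q^2q^rk'n_2,1;c)$. We write it in this form and then drop the condition $(k',c)=1$. In the added terms $k'$ is divisible by a prime $p\mid c$. By Weil's bound, \eqref{eq:trivial} and \eqref{eq:sizes}, they contribute for each $c$
\[
\ll T^\ve\frac{U\sqrt{qZ}}{\sqrt P}\Big(\frac{q^2c^2Z^4}{PT^2}+q\Big)^{1/2}\ll T^\ve(X^{3/2}P+Q).
\]
This is acceptable too.

\section{Completion of the proofs}\label{sec:end}

\subsection{Proof of Proposition \ref{prop:moment}}\label{subsec:prop}

It remains to bound $\sum_cx_c\Sigma_{1,1}(c)$ without the coprimality condition. We separate the variables in $W$ and put $n=-q^rk'n_2$. We are left with sums
\[
U\sqrt{qZ}\sum_{n\ne0}\beta(n)\sum_{c\in\cC}x'_c\frac{S(\bar q^2n,1;c)}{\sqrt c}K(-n\bar c^{\,2})\,I\Big(-\frac{nC^2}{Nc^2}\Big),\qquad N=\frac{C^2(qZ)^4}{Q^2}.
\]
Here $|x'_c|\le1$, and $\sum_n|\beta(n)|^2\ll T^\ve$ by \eqref{eq:rho} and the divisor bound. The sum is empty unless $N\gg1$. Put $X_1=qZ$. By Cauchy's inequality and Proposition~\ref{prop:sieve}, the square of the sum is
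\[
\ll T^\ve U^2C\cdot X_1\Big(\frac{C^2X_1^4}{Q^2}+CX_1^{3/2}\Big)\Big(1+\frac Q{X_1^2}\Big).
\]
When this is multiplied out, $X_1$ occurs with the exponents $5$, $3$, $5/2$ and $1/2$. They are all positive, so we may replace $X_1$ by $X$. The last bracket is then at most $2$, by \eqref{eq:params}. Since $U=Q/X$ and $C=P^2$, the sum is
\[
\ll T^\ve P^2\big(X^{3/2}P+QX^{1/4}\big).
\]
This proves Proposition~\ref{prop:moment}.\qed

\subsection{The amplified moment}

Put $\cB=Q^{9/8}+q^{5/4}T$. If $q\ge T^{4-\eta}$, then $Q^{6/5}\le T^{\eta}q^{5/4}T$. As $\eta$ is arbitrarily small, both theorems follow from \eqref{eq:GHLN} in this case, and also when $T$ is bounded. So let $T$ be large and $q\le T^{4-\eta}$. We choose
\begin{equation}\label{eq:choice}
X=T^\eta\max(q,Q^{1/2}),\qquad P=\min(Tq^{-1/4},Q^{3/8}).
\end{equation}
Then $T^{1/2-\eta}\le U\le T^{1-\eta}$ and $T^{\eta/4}\le P\le T$. So \eqref{eq:params} holds, and $\cE\ll T^{2\eta}\cB$.

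For $a_p\in[-1,1]$ let $\cA(\pi)=\sum_{p\in\cP}a_p\lambda_\pi(p)$. Then
\[
\cA(\pi)^2=2\sum_{p_1<p_2}a_{p_1}a_{p_2}\lambda_\pi(p_1p_2)+\sum_pa_p^2\lambda_\pi(p)^2.
\]
We bound the last sum by \eqref{eq:RS}. Nonnegativity and the two parts of Proposition~\ref{prop:moment} give
\begin{equation}\label{eq:amplified}
\int_{||t_\pi|-T|\le U}L(1/2,\phi\times\pi)\,\cA(\pi)^2\,d\mu(\pi)\ll T^{3\eta}P^2\cB.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Let $T=1+|t_0|$ and $\delta=T^{-\eta}$. Let $E$ be the set of real $t$ with $\sum_{p\in\cP}|\lambda_{\pi_t}(p)|\le\delta|\cP|$. If $t\in E$, then $|\lambda_{\pi_t}(p)|\le2\delta$ for at least half of the primes in $\cP$. For a given $p$, this inequality holds on a set of measure $O(\delta)$ in each unit interval. Hence $E$ meets each unit interval in measure $O(\delta)$.

If $t_1\notin E$, take $a_p=\sgn\lambda_{\pi_{t_1}}(p)$. Then $\cA(\pi_t)\ge\delta|\cP|/2$ for $|t-t_1|\le\delta/(4\log2P)$. Let $J$ be a unit interval within distance $2\log T$ of $t_0$. We can cover $J\setminus E$ by $O(\delta^{-1}\log T)$ such neighbourhoods, so \eqref{eq:amplified} gives
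\begin{equation}\label{eq:offE}
\int_{J\setminus E}|L(1/2+it,\phi\times\chi)|^2\,dt\ll T^{7\eta}\cB.
\end{equation}

Consider the entire function $F(t)=L(1/2+it,\phi\times\chi)e^{-(t-t_0)^2}$, and let $M$ be the maximum of $|F|$ on $\bbR$. We may assume that $M\ge1$. By the convexity bound, $F(t)\ll T^{O(1)}$ for $|\Im t|\le1$, and the maximum is attained within $\log T$ of $t_0$. The three lines theorem gives $F(t)\ll M$ for $|\Im t|\le1/\log T$, and therefore $F'(t)\ll M\log T$ on $\bbR$. So $|F|\ge M/2$ on an interval of length $\gg1/\log T$. At least half of this interval lies outside $E$, and \eqref{eq:offE} gives
\[
|L(1/2+it_0,\phi\times\chi)|^2\le M^2\ll T^{8\eta}\cB.
\]
Taking $\eta$ small in terms of $\ve$ proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem \ref{thm:cusp}}

We keep the value of $P$ in \eqref{eq:choice} for all forms with $T\le1+|t_j|\le2T$, and centre the weight $\Theta$ at $1+|t_j|$. This changes $\cE$ only by a bounded factor. With $a_p=\sgn(\chi(p)\lambda_j(p))$, inequality \eqref{eq:amplified} gives, for every such form,
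\begin{equation}\label{eq:individual}
L(1/2,\phi\times u_j\times\chi)\Big(\frac1P\sum_{p\in\cP}|\lambda_j(p)|\Big)^2\ll T^{4\eta}\cB.
\end{equation}

The level of $u_j$ is squarefree and its nebentypus is trivial, so $u_j$ is not dihedral. Hence $\Ad u_j$ is cuspidal on $GL(3)$ by~\cite{GJ}. It has conductor $O(Q^2)$ and Hecke eigenvalues $\lambda_j(p)^2-1$ for $p\ne q$. By \cite[Theorem 2]{XLi} we have $L(1+\ve,\Ad u_j\times\Ad u_j)\ll Q^\ve$, and so $\sum_{p\in\cP}\lambda_j(p)^4\ll PT^\ve$.

Choose an integer $\nu\ll1/\eta$ with $P^\nu\ge Q^{40}$. Call $u_j$ \emph{exceptional} if
\[
\sum_{p\in\cP}\lambda_j(p)^2\le\frac{|\cP|}{4\nu}.
\]
If $u_j$ is not exceptional, H\"older's inequality gives $\sum_{p\in\cP}|\lambda_j(p)|\gg PT^{-\ve}$, and \eqref{eq:individual} is the required bound.

We count the exceptional forms by the method of Duke--Kowalski~\cite{DK}. Split $\cP$ into $\nu$ sets $\cP_i$ whose sizes differ by at most one. For an exceptional form and every $i$,
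\[
\sum_{p\in\cP_i}(\lambda_j(p)^2-1)\le-\frac{|\cP|}{2\nu}.
\]
Let $a(n)$ be the indicator function of the products $p_1\cdots p_\nu$ with $p_i\in\cP_i$. Multiplying the $\nu$ inequalities gives
\[
\Big|\sum_na(n)\lambda_{\Ad u_j}(n)\Big|\gg_\eta|\cP|^\nu.
\]
Let $\mathfrak F$ be the set of unitary cuspidal representations of $GL(3)$, normalized as in~\cite{TZ}, with analytic conductor at most $Q_1$. Thorner--Zaman \cite[Theorem 1.1 and the remarks following it]{TZ} show that $|\mathfrak F|\ll Q_1^7$ and
\[
\sum_{\Pi\in\mathfrak F}\Big|\sum_{\substack{n\le M\\(n,q_\Pi)=1}}a(n)\lambda_\Pi(n)\Big|^2\ll(MQ_1)^\ve\big(M+Q_1^{12}|\mathfrak F|\big)\sum_{n\le M}|a(n)|^2,
\]
where $q_\Pi$ is the arithmetic conductor. We apply this with $Q_1\asymp Q^2$ and $M=(2P)^\nu$. The right side is then $O(T^\ve P^{2\nu})$, so the exceptional forms give rise to $O(T^\ve)$ representations $\Ad u_j$. By \cite[Theorem 4.1.2]{Ramakrishnan}, $\Ad u_j$ determines $u_j$ up to a twist. The twisting character must be real and unramified outside $q$, which leaves at most two choices. Hence there are $O(T^\ve)$ exceptional forms, and Theorem~\ref{thm:cusp} follows.\qed

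\end{document}
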